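\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,bbm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Or}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathbbm{1}}
\newcommand{\I}{{\rm i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ea}{\hat e_1}
\newcommand{\eb}{\hat e_2}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}

\title{Sharp variance and Gaussian fluctuations\\ for a driven dimer model}
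\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
We study the stationary driven dimer model on the honeycomb graph, a growth model in the anisotropic KPZ class. The variance of the integrated current $J(t)$ was known to be $\Or(\log t)$. For every slope and all asymmetric jump rates we prove that it equals $\pi^{-2}(\log(2\pi|\E J(t)|)+1+\gamma)+o(1)$, where $\gamma$ is Euler's constant. For symmetric rates it equals $(2\pi^2)^{-1}\log t+\Or(1)$. In both cases the fluctuations are asymptotically Gaussian. We also show that the height field is transported along the characteristics on all scales larger than $t^{1/2+\eps}$.
\end{abstract}

\section{Introduction}

Wolf~\cite{Wol91} predicted that the height of a two-dimensional growing interface fluctuates on the scale $\sqrt{\log t}$ whenever the Hessian of the speed, as a function of the slope, is indefinite. Borodin and Ferrari~\cite{BF08,BF08b} confirmed this for a totally asymmetric dynamics on lozenge tilings with a packed initial condition, and proved a central limit theorem. Their analysis rests on determinantal formulas that hold along space-like paths.

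Toninelli~\cite{Ton15} extended the dynamics to arbitrary rates $p$ and $q$ of upward and downward jumps, and showed that the translation invariant Gibbs measures are stationary. No formula for space-time correlations is known when $pq>0$. He bounded the variance of the stationary current $J(t)$ by $C\log t$ for some slopes, and conjectured that this is the true order. Chhita, Ferrari and Toninelli~\cite{CFT} proved the upper bound for all slopes. Bounds of the same kind hold for domino shuffling~\cite{CT}. To our knowledge, no matching lower bound and no limit law have been proved for the stationary process. For a related reversible model the diffusivity was recently computed in~\cite{CGT}.

In this paper we determine the variance of $J(t)$ and prove a central limit theorem, for all slopes and all rates (Theorem~\ref{thm:main}). For $p\neq q$ we obtain the constant term as well. The result extends to all space-time points at distance at least $t^{1/2+\eps}$ from the characteristic line, with no space-like condition (Theorem~\ref{thm:st}). We also prove slow decorrelation along that line (Theorem~\ref{thm:transport}). This is a stationary counterpart of the picture conjectured in~\cite{BF08b}.

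The main new ingredient is an estimate on the conditional expectation of the current, given the tiling outside a large box (Proposition~\ref{prop:cond}). Local statistics with general boundary conditions were studied in~\cite{Las,Agg}, but we need a second-order expansion with a nearly optimal error. We obtain it by revealing the boundary one edge at a time. Each step changes the inverse Kasteleyn matrix by a product of two discrete holomorphic functions, and such a product is controlled by its values near the diagonal. The estimate leads to an approximate Gaussian integration by parts formula, which we combine with monotonicity. The other tools are borrowed: the monomer identity of Chhita and Ferrari~\cite{CF15}, Wilson's contraction argument~\cite{Wil}, the Kipnis--Varadhan inequality~\cite{KV}, a multiscale replacement in the spirit of Gon\c{c}alves and Jara~\cite{GJ}, and the characteristic function version of Stein's method.

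Section~\ref{sec:results} contains the model and the results, and Section~\ref{sec:back} the background. Conditional expectations are estimated in Section~\ref{sec:cond}. Theorem~\ref{thm:transport} and the integration by parts formula are proved in Section~\ref{sec:BG}, and the other two theorems in Section~\ref{sec:fluct}.

\section{The growth model and the results}\label{sec:results}

\subsection{Perfect matchings and height function}

We use the coordinates of~\cite{CFT} on the honeycomb graph $\mathcal H$, with $\eb$ pointing upwards. The vertices are $\bullet(x)$ and $\circ(x)$, $x\in\Z^2$, and the edges are
\[
e_1(x)=(\bullet(x),\circ(x+\eb-\ea)),\quad e_2(x)=(\bullet(x),\circ(x)),\quad e_3(x)=(\bullet(x),\circ(x+\eb)).
\]
The edges $e_1(x)$ are horizontal, and dimers on them are called particles. The face just above $e_1(x)$ is labelled $x$. Write $\nabla_ih(x)=h(x+\hat e_i)-h(x)$, and let $\Id_e$ be the indicator of a dimer on $e$. The relations
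\[
\nabla_1h(x)=\Id_{e_2(x+\eb)},\qquad \nabla_2h(x)=1-\Id_{e_1(x+\eb)}
\]
identify dimer coverings with functions $h:\Z^2\to\Z$, modulo constants, such that $h(x)\le h(x+\ea)\le h(x+\eb)\le h(x)+1$.

Fix a slope $\rho$ with $0<\rho_1<\rho_2<1$, and let $\pi_\rho$ be the ergodic Gibbs measure with $\pi_\rho(\nabla h)=\rho$~\cite{KOS}. Set
\[
\theta_1=\pi(1-\rho_2),\quad \theta_2=\pi\rho_1,\quad \theta_3=\pi(\rho_2-\rho_1),\qquad a_i=\sin\theta_i .
\]
We measure distances in $\R^2$ through the complex coordinate
\[
z(x)=2(a_2x_1+a_1e^{\I\theta_3}x_2),\qquad |x|:=|z(x)| .
\]

\subsection{Dynamics and new results}

Fix $p,q\ge0$ with $p+q>0$. A particle jumps at rate $p$ to each position above it, and at rate $q$ to each position below it, that it can reach while the other particles stay fixed. In terms of heights, let
\[
m^+(y)=\min\{h(y+\ea),h(y+\eb-\ea)\},\quad m^-(y)=\max\{h(y-\ea),h(y-\eb+\ea)\},
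\]
and define $T_y^\pm h$ by changing $h$ only as follows, for $n\ge0$:
\begin{equation}\label{eq:T}
\begin{split}
T^+_yh(y-n\eb)&=\max\{h(y-n\eb),\,m^+(y)-n\},\\
T^-_yh(y+n\eb)&=\min\{h(y+n\eb),\,m^-(y)+n\}.
\end{split}
\end{equation}
Thus $T_y^+$ moves the highest particle below the face $y$ to the top edge of $y$, if this is allowed, and raises by one the faces it crosses. Each $T_y^+$ is applied at the rings of a Poisson clock of rate $p$, and each $T_y^-$ at rate $q$.

For $\pi_\rho$-almost every initial condition, the process is constructed in~\cite{Ton15} as the almost sure limit of processes with finitely many clocks. It is shown there that $\pi_\rho$ is stationary, and reversible if $p=q$. We always start from $\pi_\rho$, and we write $h_t$ for the height function and $\eta_t$ for the dimer covering. The maps~\eqref{eq:T} are increasing, so processes driven by the same clocks stay ordered.

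The integrated current is $J(t)=h_t(0)-h_0(0)$. By~\cite{Ton15,CF15},
\[
\E J(t)=(p-q)vt,\qquad v=v(\rho)=\frac{a_2a_3}{\pi a_1},
\]
and by~\cite{CFT}, $\Var J(t)=\Or(\log t)$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $0<\rho_1<\rho_2<1$, and let $t\to\infty$.
\begin{itemize}
\item[(a)] If $p\ne q$, there is $\delta>0$ such that
\begin{equation}\label{eq:main}
\Var J(t)=\frac1{\pi^2}\Big(\log\big(2\pi|p-q|vt\big)+1+\gamma\Big)+\Or(t^{-\delta}).
\end{equation}
\item[(b)] If $p=q$, then $\Var J(t)=\frac1{2\pi^2}\log t+\Or(1)$.
\end{itemize}
In both cases $(J(t)-\E J(t))/\sqrt{\Var J(t)}$ converges in law to a standard Gaussian.
\end{thm}

\begin{rem}
Up to $o(1)$, \eqref{eq:main} is the number variance of the sine process in an interval containing $|\E J(t)|$ points on average~\cite{Meh}. For $q=0$ this could be anticipated from the space-like formulas of~\cite{BF08}. We do not use those formulas.
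\end{rem}

Differentiating $v$ gives
\begin{equation}\label{eq:gradv}
\nabla v=\Big(\frac{\sin(\theta_3-\theta_2)}{a_1},\frac{a_2^2}{a_1^2}\Big),\qquad z(\nabla v)=2\pi v\,e^{\I\theta_2}.
\end{equation}
Set $\bu=(p-q)\nabla v$ and
\[
\bar h_t(x)=h_t(x)-\rho\cdot x-(p-q)vt,\qquad \bar J(x,t)=\bar h_t(x)-\bar h_0(0).
\]
The characteristic line through the origin is $x=-\bu t$.

\begin{thm}\label{thm:st}
(a) For every $\eps>0$ there is $\delta>0$ such that, as $R=|x+\bu t|\to\infty$ with $R\ge t^{1/2+\eps}$,
\[
\Var\bar J(x,t)=\pi^{-2}(\log R+1+\gamma)+\Or(R^{-\delta}),
\]
and $\bar J(x,t)/\sqrt{\log R}$ converges in law to $\mathcal N(0,\pi^{-2})$.

(b) Let $x_t=-\lfloor\bu t\rfloor$. Then $\limsup_{t\to\infty}\Var\bar J(x_t,t)/\log t\le\frac1{2\pi^2}$. Along a set of times of density one, this ratio tends to $\frac1{2\pi^2}$ and $\bar J(x_t,t)/\sqrt{\log t}$ converges in law to $\mathcal N(0,\frac1{2\pi^2})$.
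\end{thm}

Since $|\bu|=2\pi|p-q|v$, the case $p\ne q$ of Theorem~\ref{thm:main} is the case $x=0$ of Theorem~\ref{thm:st}(a).

The last result concerns smoothed heights. Fix a smooth probability density $\mathsf f$ on $\R^2$ that depends only on $|x|$ and is positive exactly when $|x|<1$. Let $\mathsf f_r(x)=r^{-2}\mathsf f(x/r)$, and let $f_r$ be the convolution of $\mathsf f_r$ with the indicator of $[-\frac12,\frac12]^2$. Then $\sum_{x\in\Z^2}f_r(x-\xi)=1$ for every $\xi\in\R^2$. Define
\[
H_t(\xi,r)=\sum_xf_r(x-\xi)\bar h_t(x),\qquad X_t(x,r)=\bar h_t(x)-H_t(x,r).
\]

\begin{thm}\label{thm:transport}
For every $\eps>0$ there is $C$ such that, for all $\xi\in\R^2$, $r\ge2$ and $t\ge0$,
\[
\big\|H_t(\xi,r)-H_0(\xi+\bu t,r)\big\|_{L^2}\le Cr^\eps\Big(\frac{\sqrt t}r+\frac t{r^2}\Big).
\]
\end{thm}

\begin{rem}
For $p\ne q$ we do not know how to remove the exceptional times in Theorem~\ref{thm:st}(b). This does not affect Theorem~\ref{thm:main}. In view of the logarithmic superdiffusivity of the anisotropic KPZ equation~\cite{CET}, we do not expect Theorem~\ref{thm:transport} to hold with $\eps=0$ when $p\ne q$. The dynamics on $\Z^2$ is not treated here.
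\end{rem}

\section{Background}\label{sec:back}

We write $A\lesssim B$ for $A\le CB$. The positive constants $C,c,\delta$ may change from line to line, and may depend on $\rho,p,q$ and on the small parameters $\eps,\kappa$. An \emph{observable} is a function of the dimer covering. We write $\|\cdot\|$ and $\|\cdot\|_1$ for the $L^2$ and $L^1$ norms, and $\langle F,G\rangle=\pi_\rho(FG)$. For a finitely supported $g$ on $\Z^2$ and a field $Z$ we set $Z(g)=\sum_xg(x)Z(x)$, and $|g|_k$ is the $\ell^k$ norm. The index $t$ is dropped in statements about a single time.

\subsection{Gibbs measures}

Let $w_e,b_e$ be the white and black endpoints of an edge $e$. The Kasteleyn matrix $K$ has weight $K(e)=a_i$ on the edges $e_i(x)$. Its inverse is $K^{-1}(\circ(x),\bullet(y))=k(x-y)$, where
\[
k(x)=\int\frac{\xi_1^{x_1}\xi_2^{x_2}}{a_2+a_3\xi_2+a_1\xi_2/\xi_1}\,d\xi
\]
and $d\xi$ is the Haar probability measure on the unit torus. The probability that a finite set of edges is occupied is the determinant of $[K(e)K^{-1}(w_e,b_{e'})]$ over that set~\cite{KOS}. We use three further facts.

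\begin{itemize}
\item[(G1)] Let $\zeta=(-e^{\I\theta_2},-e^{-\I\theta_1})$ and $\zeta^x=\zeta_1^{x_1}\zeta_2^{x_2}$. By~\cite[Lemma 4.4]{KOS},
\[
k(x)=\tfrac2\pi\Im\big(\zeta^x/z(x)\big)+\Or(|x|^{-2}).
\]
In particular $|\Cov(\Id_e,\Id_{e'})|\lesssim(1+{\rm dist}(e,e'))^{-2}$.
\item[(G2)] On the edges $e_1(x+n\eb)$, $n\in\Z$, the matrix $[K(e)K^{-1}(w_e,b_{e'})]$ is conjugate by signs to the discrete sine kernel of density $\theta_1/\pi$. The same holds on the edges $e_2(x+n\ea)$, with density $\theta_2/\pi$. Both matrices are orthogonal projections. This follows by integrating out one variable in $k$.
\item[(G3)] There are hexagonal subgraphs $\mathcal H_N$ exhausting $\mathcal H$ whose Kasteleyn matrices $K_N$, with unit weights, satisfy
\[
K_N^{-1}(\circ(x),\bullet(y))\to a_2(a_1/a_3)^{y_1-x_1}(a_2/a_3)^{y_2-x_2}\,k(x-y).
\]
See~\cite[Proposition 7.10]{Pet} and~\cite[Section 5.2]{CFT}.
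\end{itemize}

The leading term in the next lemma is classical. The more precise form is derived in Appendix~\ref{app:V}.

\begin{lem}\label{lem:V}
For $x\ne0$, $V(x):=\Var(h(x)-h(0))=\pi^{-2}(\log|x|+1+\gamma)+\Or(|x|^{-1})$.
\end{lem}

If $g$ and $g'$ have zero sum, then $\langle\bar h(g),\bar h(g')\rangle=-\frac12\sum_{x,x'}g(x)g'(x')V(x-x')$. Hence $\|\bar h(g)\|\lesssim|g|_1\sqrt{\log L}$ when the support of $g$ has diameter $\Or(L)$. Moreover, for $2\le r\le L$,
\begin{equation}\label{eq:static}
\|X(x,L)\|^2=\frac{\log L}{2\pi^2}+\Or(1),\quad \|H(\xi,r)-H(\xi',L)\|^2\lesssim1+\log\frac{L+|\xi-\xi'|}r .
\end{equation}
Finally, the mean value property of $\log|z|$ gives
\begin{equation}\label{eq:far}
|\langle X(x,L),\bar h(g)\rangle|\lesssim|g|_1/L
\end{equation}
if $g$ has zero sum and is supported at distance at least $2L$ from $x$.

\subsection{The instantaneous current}

Let $A^\pm(x)$ be the number of $y$ such that $T_y^\pm$ changes $h(x)$. The event $\{A^+(x)\ge n\}$ says that both upper slanted edges are occupied in each of the faces $x,\dots,x+(n-1)\eb$. There is a mirror description for $A^-$. By (G2) and Hadamard's inequality, $n$ consecutive horizontal edges in a column are vacant with probability at most $e^{-cn}$. So $A^\pm(x)$ and the number of faces changed by $T_y^\pm$ have exponential tails. It is proved in~\cite{CF15} that
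\begin{equation}\label{eq:CF}
\pi_\rho(A^\pm(x))=v=-\frac{a_2a_3}{a_1}\,k(\ea).
\end{equation}
We subtract the linear part of the current, and then take a local average that will remove an oscillating term:
\begin{align*}
W^\pm(x)&=A^\pm(x)-v-\nabla v\cdot\nabla\bar h(x),\\
\tilde W^\pm(x)&=W^\pm(x)+\frac{W^\pm(x+\eb)-2W^\pm(x)+W^\pm(x-\eb)}{4a_1^2}.
\end{align*}
The drift of $\bar h_t(x)$ is $\bu\cdot\nabla\bar h(x)+pW^+(x)-qW^-(x)$. Summation by parts gives
\begin{equation}\label{eq:filter}
\|W^\pm(g)-\tilde W^\pm(g)\|\lesssim|\nabla_2^2g|_1 .
\end{equation}
We omit the sign when a statement holds for both.

\subsection{Dirichlet form}

Set $D_yG=G\circ T_y^+-G$ and
\[
\cE(G)=\sum_y\|D_yG\|^2,\qquad \m_L(G)=\sum_{|y|\le L}\|D_yG\|_1\lesssim L\,\cE(G)^{1/2}.
\]
By the exponential tails, $\cE(\bar h(g))\lesssim|g|_2^2$ and $\sum_y\|D_y\bar h(g)\|_1\lesssim|g|_1$.

If $T_y^+$ raises exactly the faces of a vertical segment $[y',y]$, then $T^-_{y'}$ undoes this move. By the Gibbs property, this correspondence preserves $\pi_\rho$. We call it \emph{reversal of moves}. In particular $\cE$ is unchanged if $T^+$ is replaced by $T^-$.

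Let $Q_\ell(x)=\{y:\max_i|y_i-x_i|<\ell\}$ and $Q_\ell=Q_\ell(0)$. Denote by $\pi^{x,\ell}$ the conditional expectation given the height differences outside $Q_\ell(x)$, so that $\pi^{x,0}$ is the identity. The next lemma is essentially due to Wilson~\cite{Wil}. A proof is given in Appendix~\ref{app:P}.

\begin{lem}\label{lem:P}
We have $\|G-\pi^{x,\ell}G\|^2\lesssim\ell^2\sum_{y\in Q_\ell(x)}\|D_yG\|^2$ and $\|G-\pi^{x,\ell}G\|_1\lesssim\ell^2\sum_{y\in Q_\ell(x)}\|D_yG\|_1$.
\end{lem}

Let $P_t$ be the semigroup of $\eta_t$. Let $\|w\|_{-1}$ be the least $\Theta$ such that $|\langle G,w\rangle|\le\Theta\,\cE(G)^{1/2}$ for all $G\in L^2(\pi_\rho)$. The following estimates are standard, and (ii) is the Kipnis--Varadhan inequality. We include a proof that does not require a core for the generator.

\begin{lem}\label{lem:KV}
(i) $(p+q)\int_0^t\cE(P_sG)\,ds\le\|G\|^2-\|P_tG\|^2$.

(ii) $\|\int_0^tw_s(\eta_s)\,ds\|^2\lesssim t\sup_s\|w_s\|_{-1}^2$.

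(iii) If $p=q$, then $\cE(P_tG)\lesssim\|G\|^2/t$ and $\cE(\int_0^tP_sw\,ds)\lesssim\|w\|^2_{-1}$.
\end{lem}

\begin{proof}
For (i) take $\Phi=G(\eta_t)$ and $\Phi_s=P_{t-s}G$. For (ii) take $\Phi=\int_0^tw_s(\eta_s)ds$ and $\Phi_s=\int_s^tP_{s'-s}w_{s'}ds'$. In the Clark--Ocone representation of $\Phi$ with respect to the Poisson clocks~\cite{LP}, the integrand for the clock of $T_y^\pm$ at time $s$ is $(\Phi_s\circ T_y^\pm-\Phi_s)(\eta_{s-})$. By orthogonality,
\[
(p+q)\int_0^t\cE(\Phi_s)\,ds\le\E\Var(\Phi\,|\,\eta_0).
\]
This is (i). For (ii), combine it with $\|\Phi\|^2=2\int_0^t\langle w_s,\Phi_s\rangle ds$ and Cauchy--Schwarz.

Dividing (i) by $t$ and using Fatou's lemma gives $\cE(G)\lesssim-\langle G,\mathcal GG\rangle$ on the domain of the generator $\mathcal G$. For $p=q$ the generator is self-adjoint, and (iii) follows from the spectral theorem.
\end{proof}

\section{Conditional expectations in a box}\label{sec:cond}

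In this section we prove the following estimate.

\begin{prop}\label{prop:cond}
For every $\eps>0$ and all $\ell\ge1$,
\[
\|\pi^{x,\ell}\nabla_i\bar h(x)\|\lesssim\ell^{-1+\eps},\qquad\|\pi^{x,\ell}\tilde W(x)\|\lesssim\ell^{-2+\eps}.
\]
\end{prop}

\subsection{Finite graph}

Let $\Lambda$ be a finite set of edges, $w$ a white vertex and $b$ a black vertex. Define $N_\omega(w,b)$, for $\omega\in\{0,1\}^\Lambda$, as the coefficient of $\prod_es_e^{\omega_e}$ in
\begin{equation}\label{eq:N}
\det\begin{pmatrix}K^{-1}(w,b)&K^{-1}(w,b_{e'})\\(s_e-1)K(e)K^{-1}(w_e,b)&\delta_{ee'}+(s_e-1)K(e)K^{-1}(w_e,b_{e'})\end{pmatrix}_{e,e'\in\Lambda}.
\end{equation}
Without the first row and column, the same coefficient is the probability $\pi_\rho(\omega)$ of seeing $\omega$ on $\Lambda$. Setting $s_e=1$ shows that summing $N_\omega$ over $\omega_e$ removes $e$ from $\Lambda$.

We say that a vertex is in $Q_r$ if its coordinates are. Let $w_x=\circ(x+\eb)$ and $b_x=\bullet(x+\eb-\ea)$ be the right and left vertices of the face $x$.

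\begin{lem}\label{lem:N}
(i) There is $C_0$ such that $\sum_\omega|N_\omega(w,b)|\le\ell^{C_0}$ for all $\Lambda$, all $\ell\ge2$ and all $w,b$ in $Q_\ell$.

(ii) If $\Lambda$ contains no edge of the faces $x+j\eb$, $|j|\le n$, then
\[
-\frac{a_2a_3}{a_1}N_\omega(w_x,b_x)\ge\pi_\rho\big(\min\{A^\pm(x),n\}\,\Id_\omega\big).
\]
\end{lem}

\begin{proof}
We first work on $\mathcal H_N$, with partition function $Z$. There \eqref{eq:N} is the $(b,w)$ cofactor of the matrix with weights $s_e$ on $\Lambda$, divided by $\det K_N$. So $ZN_\omega(w,b)$ is a signed count of the matchings of $\mathcal H_N\setminus\{w,b\}$ that agree with $\omega$.

Let $\Gamma$ be the set of edges crossed by a simple dual path from a face containing $w$ to a face containing $b$. Rotating a matching along a cycle changes its sign if and only if the cycle encloses an odd number of vertices. This happens exactly when the cycle separates $w$ from $b$, that is, when it contains an odd number of edges of $\Gamma$. Giving weight $-1$ to the edges of $\Gamma$ therefore makes all signs equal, as in~\cite[Section 4.1]{CFT}.

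(i) It follows that $\sum_\omega|N_\omega(w,b)|$ is at most the modulus of \eqref{eq:N} with $\Lambda$ replaced by $\Gamma$ and $s_e=-1$. Both sides involve finitely many entries of the inverse matrix, and they change by the same factor under a gauge transformation. By (G3) the inequality holds on $\mathcal H$.

Choose the path to be a segment parallel to $\ea$ followed by one parallel to $\eb$. By (G2), the entries of row $e$ that come from the segment of $e$ have squared norm at most one, since $1-2\Pi$ is orthogonal for a projection $\Pi$. By (G1), the other entries contribute at most $C/(1+d_e)$, where $d_e$ is the distance from $e$ to the nearer of $b$ and the corner of the path. The first row has bounded norm. Hadamard's inequality bounds the determinant by $C\exp(C\sum_{e\in\Gamma}(1+d_e)^{-1})\le\ell^{C_0}$.

(ii) We use the map of~\cite{CF15}. Here $\Gamma$ can be taken empty, so all the $N_\omega(w_x,b_x)$ have the same sign. Their sum tends to $-v$ by (G3) and \eqref{eq:CF}, so this sign is negative for large $N$.

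Take a matching and an integer $1\le j\le\min\{A^+(x),n\}$. Delete the upper slanted dimers of the faces $x,\dots,x+(j-1)\eb$. Insert the lower slanted edges of the faces $x+\eb,\dots,x+(j-1)\eb$, and the top edge of $x+(j-1)\eb$. The result is a matching of $\mathcal H_N\setminus\{w_x,b_x\}$ with the same restriction to $\Lambda$. The lowest particle above $x$ determines $j$, so the map is injective. Now let $N\to\infty$; the factor $a_2a_3/a_1$ is the gauge factor in (G3). The case of $A^-$ is the mirror image.
\end{proof}

\subsection{Products of discrete holomorphic functions}

A real function $\alpha$ on white vertices is called \emph{holomorphic} in $Q_r$ if $K\alpha=0$ in $Q_r$. For $\beta$ on black vertices we require $\beta K=0$. We write $\|\cdot\|_{Q_r}$ for the maximum modulus over vertices in $Q_r$, or over pairs of such vertices.

\begin{lem}\label{lem:reg}
Let $r$ be large and let $\alpha,\beta$ be holomorphic in $Q_{2r}$, with $\|\alpha\|_{Q_{2r}},\|\beta\|_{Q_{2r}}\le1$. There are functions $\hat\alpha,\hat\beta$ on $(-\frac32,\frac32)^2$, holomorphic in $z$ and bounded by a constant, such that for $x\in Q_{3r/2}$
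\[
\alpha(\circ(x))=\Re\big(\zeta^x\hat\alpha(x/r)\big)+\Or(1/r),\quad\beta(\bullet(x))=\Re\big(\zeta^{-x}\hat\beta(x/r)\big)+\Or(1/r).
\]
\end{lem}

\begin{proof}
Let $\chi$ equal $1$ on $Q_{7r/4}$, vanish outside $Q_{15r/8}$, and have gradient $\Or(1/r)$. Then $K(\chi\alpha)$ is $\Or(1/r)$, and it is supported on $\Or(r^2)$ vertices at distance of order $r$ from $Q_{3r/2}$. Insert (G1) into $\chi\alpha=K^{-1}K(\chi\alpha)$. The main term has the stated form, and the remainder is $\Or(r^2r^{-1}r^{-2})$. The proof for $\beta$ is the same.
\end{proof}

Consequently, when $x-y=\Or(1)$,
\begin{equation}\label{eq:prod}
\alpha(\circ(x))\beta(\bullet(y))=\tfrac12\Re\big(\zeta^{x-y}\hat\alpha\hat\beta\big)+\tfrac12\Re\big(\zeta^{x+y}\hat\alpha\overline{\hat\beta}\big)+\Or(1/r),
\end{equation}
where $\hat\alpha$ and $\hat\beta$ are evaluated at $x/r$.

For a matrix $M(w,b)$ we set
\[
\Id_e[M]=K(e)M(w_e,b_e),\qquad A^\pm(x)[M]=-\frac{a_2a_3}{a_1}M(w_x,b_x),
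\]
and we extend this notation linearly, sending constants to zero. We write $\alpha\otimes\beta$ for the matrix $\alpha(w)\beta(b)$.

\begin{lem}\label{lem:cancel}
If $\alpha,\beta$ are holomorphic in $Q_r$, then $|\tilde W(0)[\alpha\otimes\beta]|\lesssim r^{-1}\|\alpha\otimes\beta\|_{Q_r}$.
\end{lem}

\begin{proof}
Apply \eqref{eq:prod} at scale $r/2$. Up to $\Or(1/r)$, we may evaluate $\hat\alpha$ and $\hat\beta$ at the origin. For $M=\zeta^{x-y}$ one finds $A^\pm[M]=\pi ve^{\I\theta_2}$ and $\nabla_ih[M]=z(\hat e_i)/2$. Hence $W[M]=0$ by \eqref{eq:gradv}. The matrix $\zeta^{x+y}$ is multiplied by $e^{-2\I\theta_1}$ under translation by $\eb$. It is therefore annihilated by the average that defines $\tilde W$, because $1+(2\cos2\theta_1-2)/(4a_1^2)=0$.
\end{proof}

The next lemma says that, under a doubling condition, $\alpha\otimes\beta$ is controlled by its averages along the diagonal. Fix a dense sequence $(g_j)$ in the unit ball of $C([-1,1]^2)$, and let
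\[
S_{r,i,j}=r^{-2}\sum_{x\in Q_r}g_j(x/r)\Id_{e_i(x)},\qquad i=1,2 .
\]
By (G1), $\Var S_{r,i,j}\lesssim r^{-2}\log r$.

\begin{lem}\label{lem:doubling}
For every $B\ge1$ there is $n$ with the following property. If $r\ge n$, if $\alpha,\beta$ are holomorphic in $Q_{2r}$, and if $\|\alpha\otimes\beta\|_{Q_{2r}}\le B\|\alpha\otimes\beta\|_{Q_r}$, then
\[
\|\alpha\otimes\beta\|_{Q_r}\le n\max_{i\le2,\ j\le n}\big|S_{r,i,j}[\alpha\otimes\beta]\big| .
\]
\end{lem}

\begin{proof}
Otherwise take a counterexample for every $n$, normalized so that $\|\alpha\|_{Q_r}=\|\beta\|_{Q_r}=1$. Both functions are then bounded by $B$ on $Q_{2r}$. By Lemma~\ref{lem:reg} and Montel's theorem, $\hat\alpha$ and $\hat\beta$ converge along a subsequence to holomorphic limits, which we denote by the same letters. By the normalization neither limit is zero, so $\hat\alpha\hat\beta\not\equiv0$.

The second term of \eqref{eq:prod} oscillates, since $\zeta_2^2\ne1$. Hence $S_{r,i,j}[\alpha\otimes\beta]$ tends to $\frac12\int g_j\Re(c_i\hat\alpha\hat\beta)$, with $c_1=-a_1e^{\I\theta_3}$ and $c_2=a_2$. All these limits vanish by assumption. As $c_1/c_2\notin\R$, we get $\hat\alpha\hat\beta\equiv0$, a contradiction.
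\end{proof}

\subsection{Proof of Proposition~\ref{prop:cond}}

Take $x=0$, $\eps$ small and $\ell$ large. Let $\Lambda=\{e^1,\dots,e^n\}$, with $n\lesssim\ell$, consist of the edges that separate two faces $y$ with $\max_i|y_i|=\ell$. By the Gibbs property, $\pi^{0,\ell}$ acts on observables supported in $Q_\ell$ as conditioning on $\Lambda$.

\emph{Step 1: a martingale.} Reveal $e^1,e^2,\dots$ in order, but record an edge only if its conditional probability $p_i$ of being occupied lies in $(0,1)$. Let $\omega^i$ be the record after $i$ steps, and set $M_i=N_{\omega^i}/\pi_\rho(\omega^i)$. Then $M_0=K^{-1}$, and $\Id_e[M_i]=\pi_\rho(\Id_e\,|\,\omega^i)$ for $e\notin\Lambda$. The increment $\Delta_i=M_i-M_{i-1}$ vanishes at an unrecorded step. At a recorded step, taking Schur complements in \eqref{eq:N} gives
\[
\Delta_i=-K(e^i)\frac{\Id_{e^i}-p_i}{p_i(1-p_i)}\,\alpha_i\otimes\beta_i,\qquad\alpha_i=M_{i-1}(\cdot,b_{e^i}),\quad\beta_i=M_{i-1}(w_{e^i},\cdot).
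\]
So $M_i$ is a martingale. The function $\alpha_i$ is a linear combination of the $K^{-1}(\cdot,b_e)$, $e\in\Lambda$, and is therefore holomorphic in $Q_{\ell/2}$. The same holds for $\beta_i$.

The possible records define disjoint cylinders in $\{0,1\}^\Lambda$. By Lemma~\ref{lem:N}(i), $\|M_i(w,b)\|_1\le\ell^{C_0}$ for $w,b$ in $Q_\ell$, whence
\begin{equation}\label{eq:apriori}
\sum_i\pi_\rho\big(\|\Delta_i\|_{Q_{\ell/2}}\big)\lesssim\ell^{C_0+5}.
\end{equation}
Let $y\in\{0,\pm\eb\}$. By Lemma~\ref{lem:N}(ii), the variable $A^\pm(y)[M_n]-\pi^{0,\ell}\min\{A^\pm(y),\lfloor\ell/2\rfloor\}$ is nonnegative. By \eqref{eq:CF} its mean is $\Or(e^{-c\ell})$. Therefore
\begin{equation}\label{eq:sumD}
\Big\|\pi^{0,\ell}\tilde W(0)-\sum_i\tilde W(0)[\Delta_i]\Big\|_1\lesssim e^{-c\ell}.
\end{equation}

\emph{Step 2: good and bad steps.} Let $r_*=\ell^{1-\eps}$. Call a recorded step \emph{good} if
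\[
\|\alpha_i\otimes\beta_i\|_{Q_{r_*}}\ge\ell^{-C_0-15}\|\alpha_i\otimes\beta_i\|_{Q_{\ell/2}},
\]
and \emph{bad} otherwise. This property is determined by $\omega^{i-1}$. By \eqref{eq:apriori}, the bad steps contribute $\Or(\ell^{-10})$ in $L^1$ to the sum in \eqref{eq:sumD}.

There are at least $\frac\eps2\log_2\ell$ scales $r=2^jr_*$ in $[r_*,\ell/4]$. At a good step, one of them satisfies the hypothesis of Lemma~\ref{lem:doubling} with $B=2^{2(C_0+15)/\eps}$. Hence, at a good step,
\[
\|\Delta_i\|^2_{Q_{r_*}}\lesssim\sum_r\sum_{S}S[\Delta_i]^2,
\]
where $S$ runs over a bounded number of the statistics $S_{r,\cdot,\cdot}$. The $S[\Delta_i]$ are the increments of the martingale $\pi_\rho(S\,|\,\omega^i)$, so that $\sum_i\|S[\Delta_i]\|^2\le\Var S$. Summing over the scales gives
\begin{equation}\label{eq:pyth}
\sum_i\pi_\rho\big(\Id_{i\text{ good}}\,\|\Delta_i\|^2_{Q_{r_*}}\big)\lesssim r_*^{-2}\log\ell .
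\end{equation}

\emph{Step 3: conclusion.} Write $Z=\pi^{0,\ell}\tilde W(0)=Z'+Z''$, where $Z'$ is the sum of $\tilde W(0)[\Delta_i]$ over the good steps. Its terms are orthogonal, so Lemma~\ref{lem:cancel} and \eqref{eq:pyth} give $\|Z'\|^2\lesssim r_*^{-4}\log\ell$. We have shown that $\|Z''\|_1\lesssim\ell^{-10}$. By Jensen's inequality $Z$ has exponential tails, uniformly in $\ell$. Thus
\[
\|Z\|^2\le\pi_\rho(Z^2\Id_{|Z|>\ell})+\|Z\|\|Z'\|+\ell\|Z''\|_1
\]
yields $\|Z\|\lesssim\ell^{-2+3\eps}$. For $\nabla_i\bar h(0)$ the same argument applies without the factor $r_*^{-1}$ from Lemma~\ref{lem:cancel}. Since $\eps$ is arbitrary, the proposition is proved.\qed

\section{Transport and integration by parts}\label{sec:BG}

\subsection{Replacement of the current}

Let $\ell_0=0$ and $\ell_j=2^{j-1}$ for $j\ge1$. For $\ell$ in this sequence, split $\tilde W=W^{<\ell}+W^{>\ell}$, where $W^{>\ell}(x)=\pi^{x,\ell}\tilde W(x)$.

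\begin{prop}\label{prop:BG}
For every $\eps\in(0,1)$, every finitely supported $g$ and every $G\in L^2(\pi_\rho)$,
\begin{gather}
\|W^{>\ell}(g)\|\lesssim(1+\ell)^{-1+\eps}|g|_2,\qquad\|W^{<\ell}(g)\|_{-1}\lesssim\ell^\eps|g|_2,\label{eq:BG1}\\
|\langle G,W^{<\ell}(g)\rangle|\lesssim\ell^5|g|_\infty\sum_y\|D_yG\|_1+e^{-c\ell}|g|_1\|G\|,\label{eq:BG2}
\end{gather}
where $y$ runs over the union of the boxes $Q_\ell(x)$ with $g(x)\ne0$.
\end{prop}

\begin{proof}
Let $U_j(x)=(\pi^{x,\ell_j}-\pi^{x,\ell_{j+1}})\tilde W(x)$. Then $\pi^{x,\ell_{j+1}}U_j(x)=0$, and $\|U_j(x)\|\lesssim2^{-j(2-\eps)}$ by Proposition~\ref{prop:cond}.

Suppose that $x$ and $x'$ are at sup-distance $d\ge2^{j+6}$. Replacing $A^\pm$ by $\min\{A^\pm,\lfloor d/4\rfloor\}$ changes $U_j(x')$ by $\Or(e^{-cd})$ in $L^2$. By the Gibbs property, the new variable is supported in $Q_{d/2}(x')$, so it is orthogonal to $U_j(x)$. Hence $\sum_{x'}|\langle U_j(x),U_j(x')\rangle|\lesssim2^{-2j(1-\eps)}$, and $\|U_j(g)\|\lesssim2^{-j(1-\eps)}|g|_2$. Summing over $\ell_j\ge\ell$ proves the first bound.

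By Lemma~\ref{lem:P},
\[
|\langle G,U_j(x)\rangle|\lesssim2^{-j(1-\eps)}\Big(\sum_{y\in Q_{\ell_{j+1}}(x)}\|D_yG\|^2\Big)^{1/2}.
\]
Each $y$ lies in $\Or(4^j)$ of these boxes, so Cauchy--Schwarz gives $\|U_j(g)\|_{-1}\lesssim2^{j\eps}|g|_2$. Summing over $\ell_j<\ell$ proves the second bound.

For \eqref{eq:BG2}, write $\langle G,W^{<\ell}(x)\rangle=\langle G-\pi^{x,\ell}G,\tilde W(x)\rangle$. On $\{|\tilde W(x)|\le\ell\}$ use the $L^1$ bound of Lemma~\ref{lem:P}, and on the complement use the exponential tails. Then sum over $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
Let $g_s(x)=f_r(x-\xi-\bu(t-s))$. The difference to be estimated is $\bar h_t(g_t)-\bar h_0(g_0)$. It is the sum of a martingale, of variance $\Or(t\sup_s|g_s|_2^2)=\Or(t/r^2)$, and of the time integral of
\[
\big[\bar h_s(\partial_sg_s)+(\bu\cdot\nabla\bar h_s)(g_s)\big]+pW^+(g_s)-qW^-(g_s).
\]
After summation by parts, the bracket is $\bar h_s$ tested against a zero-sum function of $\ell^1$ norm $\Or(r^{-2})$. So its norm is $\Or(r^{-2}\sqrt{\log r})$. By \eqref{eq:filter}, we may replace $W$ by $\tilde W$ at cost $\Or(r^{-2})$. Apply \eqref{eq:BG1} with $\ell$ of order $r$. The part $W^{>\ell}$ contributes $\Or(tr^{-2+\eps})$. By Lemma~\ref{lem:KV}(ii), the part $W^{<\ell}$ contributes $\Or(\sqrt t\,r^{-1+\eps})$.
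\end{proof}

\subsection{Gaussian integration by parts}

By \eqref{eq:gradv}, the operator
\[
\cL=\partial_1^2-\partial_1\partial_2+\partial_2(\nabla v\cdot\partial)
\]
is $4a_2^2a_3^2$ times the Laplacian in the coordinate $z$. For $r\le L/2$, let $\varphi_{r,L}$ be the radial solution of $-\cL\varphi=\mathsf f_r-\mathsf f_L$ that vanishes for $|x|\ge L$. It is nonnegative, and
\[
|\varphi_{r,L}|_\infty\lesssim\log L,\qquad|\varphi_{r,L}|_2\lesssim L,\qquad|\partial^n\varphi_{r,L}(x)|\lesssim(r+|x|)^{-n}\quad(n=1,2,3).
\]
By scaling, $\varphi_{L,2L}(x)\ge c$ for $|x|\le L$. Set $Y_{r,L}=H(0,r)-H(0,L)$. From now on $L$ is large.

\begin{prop}\label{prop:ibp}
For every $\kappa\in(0,1)$ there is $\delta>0$ such that, for $L^\kappa\le r\le L/2$ and $G\in L^2(\pi_\rho)$,
\begin{equation}\label{eq:ibp}
\Big|\langle G,Y_{r,L}\rangle-\sum_y\varphi_{r,L}(y)\,\pi_\rho(D_yG)\Big|\lesssim L^{-\delta}\big(\m_{2L}(G)+\|G\|\big).
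\end{equation}
Moreover, the sum over $y$ is $\Or(\sqrt{\log L}\,\|G\|)$.
\end{prop}

\begin{proof}
Write $\varphi=\varphi_{r,L}$ and $g(x)=\varphi(x)-\varphi(x-\eb)$. Let $I^\pm(y)=\pm(m^\pm(y)-h(y))$, which is the indicator that $T_y^\pm$ changes the configuration. We start from the identity
\[
I^-(y+\eb)-I^+(y)=h(y)+h(y+\eb)-h(y+\ea)-h(y+\eb-\ea).
\]
It is a local form of the cancellation behind~\cite{LRS,Wil} and behind the stationarity of $\pi_\rho$ in~\cite{Ton15}. By reversal of moves,
\[
\sum_y\varphi(y)\,\pi_\rho\big(I^+(y)\,G\circ T_y^+\big)=\sum_{y'\le y}\varphi(y)\,\pi_\rho\big(G;\ T_{y'}^-\text{ lowers exactly }[y',y]\big).
\]
Insert $\varphi(y)=\varphi(y'-\eb)+\sum_{x\in[y',y]}g(x)$ on the right. We obtain the exact formula
\[
\sum_y\varphi(y)\pi_\rho(D_yG)=\langle G,\Xi\rangle,\qquad\Xi=\sum_y\varphi(y)\big(I^-(y+\eb)-I^+(y)\big)+A^-(g).
\]
Now substitute $A^-=v+\nabla v\cdot\nabla\bar h+W^-$ and sum by parts. This gives $\Xi=\bar h(g')+W^-(g)$, where $g'$ has zero sum and equals $-\cL\varphi$ up to third derivatives of $\varphi$. Hence $|g'-(f_r-f_L)|_1\lesssim1/r$. Together with \eqref{eq:filter}, this yields
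\[
\|\Xi-Y_{r,L}-\tilde W^-(g)\|\lesssim r^{-1}\sqrt{\log L}.
\]
We have $|g|_\infty\lesssim1/r$, $|g|_2\lesssim\sqrt{\log L}$ and $|g|_1\lesssim L$. To get \eqref{eq:ibp}, take $\ell$ of order $L^{\kappa/6}$, and use \eqref{eq:BG2} for $W^{<\ell}$ and \eqref{eq:BG1} for $W^{>\ell}$. Finally, \eqref{eq:BG1} with $\ell=0$ gives $\|\Xi\|\lesssim\sqrt{\log L}$.
\end{proof}

\begin{cor}\label{cor:dec}
Let $X=X(0,L)$ and $\kappa\in(0,\frac14]$. For some $\delta=\delta(\kappa)>0$,
\begin{align}
|\langle G,X\rangle|&\lesssim L^{5\kappa}\m_{2L}(G)+L^{-\delta}\|G\|,\label{eq:dec1}\\
|\langle G,X\rangle|&\lesssim L\,\cE(G)^{1/2}+L^{-\delta}\|G\|.\label{eq:dec2}
\end{align}
For every $\lambda\in\R$, uniformly over complex observables with $|G|\le1$ and $\m_{2L}(G)\le(\log L)^{-2}$,
\begin{equation}\label{eq:dec3}
\pi_\rho\big(Ge^{\I\lambda X/\sqrt{\log L}}\big)-e^{-\lambda^2/4\pi^2}\pi_\rho(G)\to0\qquad\text{as }L\to\infty.
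\end{equation}
\end{cor}

\begin{proof}
Put $r=L^\kappa$, $\varphi=\varphi_{r,L}$ and $Y=Y_{r,L}$, so that $X=X(0,r)+Y$. For $Y$, both \eqref{eq:dec1} and \eqref{eq:dec2} follow from \eqref{eq:ibp} and the bounds on $\varphi$.

The variable $X(0,r)$ is a combination of gradients within distance $\Or(r)$ of the origin, with total weight $\Or(r)$. Thus $|X(0,r)|\lesssim r$. With $\ell=\lceil r^2\rceil$, Proposition~\ref{prop:cond} and the tower property give $\|\pi^{0,\ell}X(0,r)\|\lesssim r^{-1/2}$. Therefore
\[
|\langle G,X(0,r)\rangle|\lesssim r\|G-\pi^{0,\ell}G\|_1+r^{-1/2}\|G\|.
\]
By Lemma~\ref{lem:P}, the first term is bounded both by $Cr^5\m_{2L}(G)$ and by $Cr^3\cE(G)^{1/2}$. This proves the two inequalities.

For \eqref{eq:dec3}, let $\Sigma=\sum_y\varphi(y)D_yY$ and $g=\varphi\cdot(f_r-f_L)$. Since $\varphi$ has gradient $\Or(1/r)$, we have $\|\Sigma-A^+(g)\|_1\lesssim1/r$. Write $A^+-v=W^++\nabla v\cdot\nabla\bar h$. Then \eqref{eq:filter}, \eqref{eq:BG1} and (G1) bound the standard deviation of $A^+(g)$ by $C(\log L)^2/r$. Also $\pi_\rho(\Sigma)=\|Y\|^2+\Or(L^{-\delta})$, by \eqref{eq:ibp} with $G=Y$. Hence
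\[
\big\|\Sigma-\|Y\|^2\big\|_1\lesssim L^{-\delta}.
\]

For $|\mu|\le1$ let $G_\mu=Ge^{\I\mu Y}$ and $\chi(\mu)=\pi_\rho(G_\mu)$. Then $\m_{2L}(G_\mu)\lesssim1$, and
\[
|D_yG_\mu-\I\mu G_\mu D_yY|\le|D_yG|+(D_yY)^2 .
\]
Apply \eqref{eq:ibp} to $G_\mu$ and use $\cE(Y)\lesssim r^{-2}$. We find
\[
\chi'(\mu)=\I\langle G_\mu,Y\rangle=-\mu\|Y\|^2\chi(\mu)+\Or\big(\m_{2L}(G)\log L+L^{-\delta}\big).
\]
So $\chi(\mu)=e^{-\mu^2\|Y\|^2/2}\chi(0)+o(1)$. Take $\mu=\lambda/\sqrt{\log L}$. By \eqref{eq:static}, $\|X-Y\|^2\le\kappa\log L+C$. Letting first $L\to\infty$ and then $\kappa\to0$ gives \eqref{eq:dec3}.
\end{proof}

\section{Large time height fluctuations}\label{sec:fluct}

By Corollary~\ref{cor:dec}, two times decouple as soon as local moves at time $0$ have little influence on the height at time $t$. We first use monotonicity to express this influence as a covariance.

Fix $x$ and $t$, and let $F(h)=\E[\bar h_t(x)\,|\,h_0=h]$. For $|\xi|=20L$ consider the observable
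\begin{equation}\label{eq:G}
G=F-H(\xi,L).
\end{equation}
By monotonicity of the dynamics, $D_yF\ge0$. For $|y|\le16L$, the move $T_y^+$ affects $H(\xi,L)$ only if the particle crosses at least $cL$ faces. Therefore
\begin{equation}\label{eq:pos}
\sum_{|y|\le16L}\|D_yG-D_yF\|_1\lesssim e^{-cL}.
\end{equation}
Since $\varphi_{8L,16L}\ge c$ on $\{|y|\le8L\}$, the last statement of Proposition~\ref{prop:ibp} gives
\begin{equation}\label{eq:mass0}
\m_{8L}(G)\lesssim\sqrt{\log L}\,\|G\|+e^{-cL}.
\end{equation}

\subsection{Away from the characteristic: proof of Theorem~\ref{thm:st}(a)}

Let $\xi=x+\bu t$ and $L=R/20$. Write $X_t=X_t(x,L)$ and $X_0=X_0(0,L)$. We use $\approx$ for equality up to $\Or(R^{-\delta})$, in $L^2$ in the case of random variables. Since $R\ge t^{1/2+\eps}$, Theorem~\ref{thm:transport} gives
\begin{equation}\label{eq:tr}
H_t(\xi',r)\approx H_0(\xi'+\bu t,r)\qquad\text{for all }\xi'\in\R^2\text{ and }L\le r\le4L.
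\end{equation}
In particular, the observable \eqref{eq:G} satisfies $G\approx\E[X_t\,|\,\eta_0]$ and $\|G\|\lesssim\sqrt{\log R}$.

\emph{The influence of local moves.} By \eqref{eq:tr} and \eqref{eq:far},
\[
\langle G,Y_{2L,4L}\rangle\approx\E\big[X_t\,\big(H_t(-\bu t,2L)-H_t(-\bu t,4L)\big)\big]\approx0,
\]
because the middle term involves a single time and $|x+\bu t|=20L$. Now apply \eqref{eq:ibp} with $\varphi_{2L,4L}$, and use \eqref{eq:pos} and \eqref{eq:mass0}. We obtain, for some $\delta_1>0$,
\begin{equation}\label{eq:mass}
\m_{2L}(G)\lesssim R^{-\delta_1}.
\end{equation}
Choosing $\kappa<\delta_1/5$ in \eqref{eq:dec1} gives $\E[X_tX_0]\approx\langle G,X_0\rangle\approx0$.

\emph{The variance.} Let $M=H_0(\xi,L)-H_0(0,L)$. By \eqref{eq:tr},
\[
\bar J(x,t)\approx X_t-X_0+M,\qquad M\approx H_t(x,L)-H_t(-\bu t,L).
\]
Let $\hat\xi$ be a lattice point nearest to $\xi$, and $\hat X=X_0(\hat\xi,L)$. Moving the centre of $H(\cdot,L)$ by $\Or(1)$ changes it by $\Or(L^{-1}\sqrt{\log L})$ in $L^2$. Hence
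\[
\bar h_0(\hat\xi)-\bar h_0(0)\approx\hat X-X_0+M.
\]
We compare the second moments of the two decompositions. By stationarity and translation invariance, $\|X_t\|=\|\hat X\|$ and $\E[X_tM]\approx\E[\hat XM]$. We have just shown that $\E[X_tX_0]\approx0$, and $\E[\hat XX_0]\approx0$ by \eqref{eq:far}. Thus $\Var\bar J(x,t)\approx V(\hat\xi)$, and Lemma~\ref{lem:V} gives the formula for the variance.

\emph{The limit law.} Let $X'=\bar h_t(x)-H_0(\xi,L)\approx X_t$ and $G'=\E[e^{\I\lambda X'/\sqrt{\log L}}\,|\,\eta_0]$. Run the processes started from $h$ and from $T_y^+h$ with the same clocks. They stay ordered, so
\[
|D_yG'|\le|\lambda|\big(D_yF+|D_yH(\xi,L)|\big).
\]
By \eqref{eq:pos} and \eqref{eq:mass}, $\m_{2L}(G')\lesssim R^{-\delta_1}$. Apply \eqref{eq:dec3} to $G'$, and then to the constant $1$ to evaluate $\pi_\rho(G')$. This gives
\[
\E\,e^{\I\lambda(X'-X_0)/\sqrt{\log L}}\to e^{-\lambda^2/2\pi^2}.
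\]
Since $\|M\|\lesssim1$ by \eqref{eq:static}, the central limit theorem follows.\qed

\subsection{Symmetric rates: end of the proof of Theorem~\ref{thm:main}}

Let $p=q$ and $L=\sqrt t$. Write $X_s=X_s(0,L)$ and $M=H_t(0,L)-H_0(0,L)$, so that $J(t)=X_t-X_0+M$.

The drift of $H_s(0,L)$ is $w=p(A^+-A^-)(f_L)$. By reversal of moves,
\[
\langle G,w\rangle=-p\sum_y\langle D_yG,D_yH(0,L)\rangle\qquad\text{for all }G\in L^2(\pi_\rho).
\]
Hence $\|w\|_{-1}\lesssim1/L$. The martingale part of $M$ has variance $\Or(t/L^2)$, so Lemma~\ref{lem:KV}(ii) gives $\|M\|\lesssim1$. By Lemma~\ref{lem:KV}(iii), the observable $\E[M\,|\,\eta_0]=\int_0^tP_sw\,ds$ has $\cE\lesssim L^{-2}$. So \eqref{eq:dec2} gives $\E[X_0M]=\Or(1)$, and by reversibility $\E[X_tM]=-\E[X_0M]$.

Next let $X=X(0,L)$ and $\sigma^2=\E[X_tX_0]=\|P_{t/2}X\|^2$. By \eqref{eq:dec2} and Lemma~\ref{lem:KV}(iii),
\[
\sigma^2=\langle P_tX,X\rangle\lesssim L\,\cE(P_tX)^{1/2}+1\lesssim\sigma+1.
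\]
Thus $\sigma\lesssim1$, and $\Var J(t)=2\|X\|^2+\Or(1)=\frac1{2\pi^2}\log t+\Or(1)$.

For the limit law take $L'=\sqrt t/(\log t)^3$. By \eqref{eq:static}, $J(t)$ differs from $X_t(0,L')-X_0(0,L')$ by $\Or(\sqrt{\log\log t})$ in $L^2$. The observable $G'=P_te^{\I\lambda X(0,L')/\sqrt{\log L'}}$ has $\cE(G')\lesssim1/t$, and therefore $\m_{2L'}(G')\lesssim(\log t)^{-3}$. We conclude by applying \eqref{eq:dec3} twice, as above.\qed

\subsection{On the characteristic: proof of Theorem~\ref{thm:st}(b)}

Fix a small $\eps>0$, and let $x=x_t$ and $L=t^{1/2+\eps}$. In this proof the constant $C$ does not depend on $\eps$, and $t$ is large depending on $\eps$. By Theorem~\ref{thm:transport},
\begin{equation}\label{eq:char}
\|\bar J(x,t)-X_t(x,L)+X_0(0,L)\|\le C .
\end{equation}

\emph{Upper bound.} Let $G$ be as in \eqref{eq:G}, with any $\xi$ such that $|\xi|=20L$. By Theorem~\ref{thm:transport} and \eqref{eq:static}, $G$ differs from $\E[X_t(x,L)\,|\,\eta_0]$ by at most $C$ in $L^2$. Let $r=L^\eps$. Since $\varphi_{r,L}\ge0$, the bounds \eqref{eq:ibp}, \eqref{eq:pos} and \eqref{eq:mass0} give $\langle G,Y_{r,L}\rangle\ge-o(1)$. By Cauchy--Schwarz, $|\langle G,X(0,r)\rangle|\le C\sqrt\eps\log t$. Hence
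\[
\E[X_t(x,L)X_0(0,L)]\ge-C\sqrt\eps\log t .
\]
With \eqref{eq:static} and \eqref{eq:char}, this yields $\Var\bar J(x,t)\le(\frac1{2\pi^2}+C\sqrt\eps)\log t$. Now let $\eps\to0$.

\emph{Typical times.} For dyadic $T$ and $t\in[T,2T]$, let $L'=T^{1/2-\eps}$. By \eqref{eq:static}, the bound \eqref{eq:char} holds with $L'$ in place of $L$ and $C\sqrt{\eps\log t}$ on the right.

Let $G'$ be either $X(0,L')$ or $e^{\I\lambda X(0,L')/\sqrt{\log L'}}$. By Lemma~\ref{lem:KV}(i), $\cE(P_tG')\le T^{-1+\eps}$ for all $t\in[T,2T]$ outside a set of measure $\Or(T^{1-\eps}\log T)$. For such $t$ we have $L'\cE(P_tG')^{1/2}\le T^{-\eps/2}$. The same is true after translating $G'$ by $x$, because $\cE$ and $P_t$ commute with translations.

Along these times, \eqref{eq:dec2} gives $\E[X_t(x,L')X_0(0,L')]\to0$. By \eqref{eq:dec3}, the characteristic function at $\lambda$ of $(X_t(x,L')-X_0(0,L'))/\sqrt{\log L'}$ tends to $e^{-\lambda^2/2\pi^2}$. Each pair $(\eps,\lambda)$ excludes a set of times of density zero. A diagonal argument over $\eps\to0$ and rational $\lambda$ finishes the proof.\qed

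\appendix

\section{Variance of height differences}\label{app:V}

We prove Lemma~\ref{lem:V}. The covariance of $\nabla_ih(x)$ and $\nabla_jh(0)$ equals $\frac12\nabla_i\nabla_jV(x-\hat e_j)$. By the determinantal formula and (G1), it also equals
\[
-\frac1{2\pi^2}\Re\frac{z(\hat e_i)z(\hat e_j)}{z(x)^2}+\frac{\Re(c_{ij}\zeta^{2x})}{|x|^2}+\Or(|x|^{-3})
\]
for some constants $c_{ij}$. The first term is $\frac1{2\pi^2}\partial_i\partial_j\log|x|$. So $V_0=V-\pi^{-2}\log|\cdot|$ has second differences given by an oscillating term of size $|x|^{-2}$ plus $\Or(|x|^{-3})$.

Since $\zeta_1^2\ne1$ and $\zeta_2^2\ne1$, Abel summation along segments parallel to the axes shows that $\nabla_iV_0$ varies by $\Or(n^{-2})$ on $Q_{2n}\setminus Q_n$. Hence $\nabla_iV_0$ has a limit at infinity, attained at rate $|x|^{-2}$. The limit is zero because $V_0$ is even. Summing once more, $V_0$ is a constant plus $\Or(1/|x|)$.

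To identify the constant, use (G2) and $\sum_{j\ge1}j^{-2}\sin^2(j\theta)=\theta(\pi-\theta)/2$:
\[
V(n\eb)=\frac1{\pi^2}\sum_{j\ge1}\min\{j,n\}\frac{1-\cos(2j\theta_1)}{j^2}=\frac{\log(2a_1n)+1+\gamma}{\pi^2}+o(1).
\]
Since $|n\eb|=2a_1n$, the lemma follows.

\section{Poincar\'e inequality}\label{app:P}

We prove Lemma~\ref{lem:P}, following~\cite{Wil}. Freeze the heights outside $Q_\ell$, and let $\mu$ be the uniform measure on their extensions. Consider the chain that resamples each column of $Q_\ell$ at rate one, given everything else.

In such an update the particles are independent and uniform on intervals. The highest and lowest possible outcomes are $\min\{m^+,u^+\}$ and $\max\{m^-,u^-\}$, where $u^\pm$ depend only on the frozen heights. These are increasing in the configuration, so the chain has a monotone coupling. The mean of the new column sum is the average of the sums of the two extreme outcomes.

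For ordered configurations $h\le h'$, let $S_j$ be the sum of $h'-h$ over column $j$, so that $S_{\pm\ell}=0$. Taking a minimum or maximum with $u^\pm$ does not increase differences, and
\[
m^+(y)+m^-(y+\eb)=h(y+\ea)+h(y+\eb-\ea).
\]
So after an update of column $j$, the mean of $S_j$ is at most $\frac12(S_{j-1}+S_{j+1})$. It follows that $\sum_{|j|<\ell}\cos(\frac{\pi j}{2\ell})S_j$ decays in mean at rate at least $1-\cos\frac\pi{2\ell}$. The spectral gap is therefore at least $c\ell^{-2}$.

By the Efron--Stein inequality within a column, the Dirichlet form of this chain is at most $\sum_{y\in Q_\ell}\mu((D_yG)^2)$, where only moves inside $Q_\ell$ are counted. This proves the $L^2$ bound. For an indicator $G$ we have $\mu(|G-\mu(G)|)=2\Var_\mu G$ and $(D_yG)^2=|D_yG|$. The $L^1$ bound follows by integrating over level sets, separately for real and imaginary parts. It remains to average over the frozen heights.

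\end{document}
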